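\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\fI}{\mathfrak i}
\newcommand{\fJ}{\mathfrak j}
\newcommand{\Xb}{\overline X}
\newcommand{\Zb}{\overline Z}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gal}{Gal}

\title{Equivariant Nagata compactification\\ for arbitrary algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a group scheme of finite type over a field, acting on a
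separated algebraic space $X$ of finite type. We prove that $X$ embeds
equivariantly as an open subspace of a proper algebraic space. The latter
can be taken to be a scheme if $X$ is a scheme, and a projective scheme if
$X$ is quasi-projective. The group need not be affine, smooth or connected,
and $X$ need not be normal or reduced. This extends theorems of Sumihiro
and Brion, and answers a question of Brion.
\end{abstract}

\section{Introduction}

Let $k$ be any field. An \emph{algebraic group} is a group scheme of finite
type over $k$. A \emph{space} is a separated algebraic space of finite type
over $k$, and a \emph{variety} is a space which is an integral scheme. A
\emph{completion} of a space $X$ is a schematically dense open immersion
$X\to\Xb$, where $\Xb$ is proper over $k$. If an algebraic group $G$ acts
on $X$, the completion is \emph{equivariant} when the action extends to
$\Xb$.

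\subsection*{Previous results}

Without a group action, completions exist by Nagata \cite{Na} for schemes,
and by Conrad, Lieblich and Olsson \cite{CLO} for algebraic spaces. The
strongest general equivariant results that we know are the following.
\begin{itemize}
\item If $G$ is \emph{smooth and affine}, every \emph{normal} $G$-variety
has an equivariant completion by a variety (Sumihiro
\cite[Thm.~3]{Su74}, \cite[Thm.~4.13]{Su75}).
\item If $G$ is \emph{smooth}, every \emph{normal quasi-projective}
$G$-variety has a projective equivariant completion (Brion
\cite[Thm.~2]{Br22}; see \cite{Br17a} for connected groups). As a
consequence, every action of a smooth group on a variety has a normal
projective birational model.
\item For arbitrary $G$, homogeneous spaces $G/H$ have projective
equivariant completions \cite[Thm.~5.2.2]{Br17b}, and smooth $G$-varieties
have projective birational models \cite[\S7]{Br22}. Models for non-smooth
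groups are studied further in \cite{Br26}, by means of equivariant
normality.
\end{itemize}
In the introduction of \cite{Br22}, Brion leaves open whether Sumihiro's
theorem holds for an arbitrary smooth algebraic group.

\subsection*{New results}

We show that no hypothesis on the group or on the singularities is needed.

\begin{main}\label{thm:main}
Let $G$ be an algebraic group over a field, and let $X$ be a $G$-space.
\begin{enumerate}
\item[\rm(a)] $X$ has an equivariant completion $\Xb$.
\item[\rm(b)] If $X$ is a scheme, $\Xb$ can be taken to be a scheme.
\item[\rm(c)] If $X$ is a scheme with an ample line bundle $L$, then $\Xb$
can be taken to be a projective scheme on which a positive power of $L$
extends to an ample line bundle.
\end{enumerate}
\end{main}

Part (c) removes from \cite[Thm.~2]{Br22} the assumptions that $G$ be
smooth and that $X$ be normal, irreducible and reduced. Part (b) removes
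quasi-projectivity as well, at the necessary cost of replacing
``projective'' by ``proper''. Part (a) is the equivariant form, over a
field, of the theorem of \cite{CLO}. The first assertion below answers
Brion's question.

\begin{maincor}\label{cor:main}
Let $G$ be an algebraic group.
\begin{enumerate}
\item[\rm(i)] If $G$ is smooth, every normal $G$-variety has an equivariant
completion by a normal proper variety. In characteristic $0$, every smooth
$G$-variety has an equivariant completion by a smooth proper variety whose
boundary is a simple normal crossings divisor.
\item[\rm(ii)] Every equivariant morphism of $G$-spaces factors
equivariantly as an open immersion followed by a proper morphism. For a
morphism of schemes, the intermediate space can be taken to be a scheme.
\item[\rm(iii)] Let $U$ be a stable quasi-projective open subscheme of a
$G$-space $X$. There is a stable closed subspace of $X$, with support
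$X\setminus U$, whose blow-up is a quasi-projective scheme.
\end{enumerate}
\end{maincor}

\subsection*{Method and credits}

Sumihiro's proof starts from a cover by stable quasi-projective open
subsets. Without normality such a cover need not exist, even for connected
groups. Here is an example of a type going back to Raynaud
\cite[XIII]{Ra}. Let $x$ be a non-torsion point of a complex elliptic curve
$E$, and let $X$ be the $E$-variety obtained from $E\times\mathbb A^1$ by
identifying $(y,0)$ with $(y+x,1)$. A stable open subset containing the
double curve has normalization $E\times V$, with $V$ open in $\mathbb A^1$.
Every line bundle on $E\times V$ comes from $E$. If it descends, it is
invariant under translation by $x$, so it has degree $0$ and is not ample.

We use stratifications instead of covers. The main step
(Proposition~\ref{prop:glue}) says that $X$ has an equivariant completion
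as soon as a stable closed subspace $Z$ and its complement both have one.
To prove it, we attach a completion of $Z$ to $X$ by a pushout. The group
acts on this pushout, which is usually not noetherian. We show that it also
acts on suitable approximations of finite type
(Proposition~\ref{prop:envelope}). Noetherian induction then reduces (a),
for smooth groups, to Brion's birational theorem. For (b) and (c) we choose
a good blow-up without regard to the action, and then blow up the sum of
the translates of its ideal.

Pushouts of this kind were used in proofs of Nagata-type theorems by
Temkin, Rydh and Temkin--Tyomkin; see \cite[\S1.1]{TT}. Gluing after
blowing up is the classical technique of Nagata and Raynaud--Gruson.
Equivariant flattening is known in greater generality through work of Rydh
and McQuillan (see \cite{Ry,McQ} and the references in \cite{Ry}); we give
a short proof of the case we need. The use of coinduction and of Frobenius
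follows \cite[\S\S5, 7]{Br22}.

\section{Conventions and quoted results}

Ideals are coherent unless indicated otherwise. Local computations on
algebraic spaces take place on affine \'etale charts. We write
$k_s\subset\bar k$ for a separable and an algebraic closure of $k$.

For a $G$-space $Y$, the action and the projection
$a,\pr\colon G\times Y\to Y$ are flat. An ideal $J$ is \emph{stable} if
$a^*J=\pr^*J$. Blow-ups, schematic closures and direct images commute with
flat base change. Hence the action lifts to the blow-up of a stable ideal
(a \emph{stable blow-up}), the schematic closure of a stable subspace is
stable, and direct images of equivariant quasi-coherent sheaves under
equivariant morphisms are equivariant.

If $G$ is smooth, the complement of a stable open subspace is stable for
its reduced structure. Moreover $G(k_s)$ is then schematically dense in
$G_{k_s}$, so $J$ is stable as soon as $J_{k_s}$ is stable under $G(k_s)$.

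Let $U\subset Y$ be open. A blow-up of $Y$ is \emph{$U$-admissible} if its
centre is disjoint from $U$. We call it a \emph{$U$-blow-up} if its centre
has support exactly $Y\setminus U$. In a $U$-blow-up, $U$ is the complement
of an effective Cartier divisor, and so is schematically dense. An
$X$-admissible blow-up of a completion of $X$ is again a completion. It
inherits the properties in Theorem~\ref{thm:main}(b) and (c): if $A$ is
ample and $E$ is the exceptional divisor of the blow-up $\pi$, then
$\pi^*A^m(-E)$ is ample for $m\gg0$.

Besides Nagata's theorem and standard facts, we use the following results.

\begin{enumerate}
\item[(R1)] \emph{Flattening} \cite[I, Thm.~5.7.9]{RG}. Let $T\to Y$ be a
morphism of spaces, $U\subset Y$ an open subspace, and $F$ a coherent sheaf
on $T$ which is flat over $U$. There is a $U$-blow-up $Y'\to Y$ such that
the strict transform of $F$ is flat over $Y'$. Here the strict transform is
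the pull-back of $F$ to $T\times_YY'$, modulo the sections which vanish
over $U$. (The reference gives a $U$-admissible blow-up; multiply its ideal
by an ideal defining $Y\setminus U$.)

\item[(R2)] \emph{Ferrand pushouts.} Let $Z\to X$ be a closed immersion of
spaces and $Z\to\Zb$ an affine open immersion of spaces. The pushout
$P=X\sqcup_Z\Zb$ exists in algebraic spaces, and it is quasi-compact and
separated. The map $X\to P$ is an open immersion, $\Zb\to P$ is a closed
immersion, and $X\times_P\Zb=Z$. The square remains a pushout after flat
base change on $P$. For affine $X$ and $\Zb$, the pushout is
$\Spec(\cO(X)\times_{\cO(Z)}\cO(\Zb))$. Existence is
\cite[Thm.~4.2]{AHHR}. The properties are proved in \cite{TT}; see in
particular Theorems 6.3.5 and 6.4.1 there.

\item[(R3)] \emph{Approximation.} A quasi-compact separated algebraic space
over $k$ has an affine morphism to a space. This follows from
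\cite[Thm.~1.2.2]{CLO} by base change from $\mathbb Z$ to $k$.

\item[(R4)] An equivariant quasi-coherent sheaf on a $G$-space $Y$ is the
filtered union of its equivariant coherent subsheaves
(\cite[Prop.~15.4]{LMB}, applied to $[Y/G]$).

\item[(R5)] \emph{Birational models} \cite[Thms.~1, 2]{Br22}. If $G$ is
smooth, every $G$-variety has a dense stable open subset which admits an
equivariant completion.
\end{enumerate}

\noindent\textbf{In Sections \ref{sec:avg}--\ref{sec:scheme} the group $G$
is smooth.}

\section{Averaging ideals}\label{sec:avg}

Let $J$ be an ideal on a $G$-space $Y$. The ideal
$\sum_{g\in G(k_s)}g(J_{k_s})$ is stable under $G(k_s)$ and under
$\Gal(k_s/k)$. It therefore descends to a stable ideal $J^G\supset J$ on
$Y$. If the zero set of $J$ is the complement of a stable open subspace,
then $J^G$ has the same zero set.

\begin{lemma}\label{lem:avg}
Let $Y'=\Bl_{J^G}Y$, and let $\Omega\subset Y'$ be the open subspace on
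which $J\cO_{Y'}=J^G\cO_{Y'}$.
\begin{enumerate}
\item[\rm(i)] The translates $g\Omega_{k_s}$, for $g\in G(k_s)$, cover
$Y'_{k_s}$.
\item[\rm(ii)] The natural $Y$-morphism $\rho\colon\Omega\to\Bl_JY$ is
affine.
\end{enumerate}
\end{lemma}

\begin{proof}
In a local ring, an invertible ideal which is a sum of ideals equals one of
them. The locus where $g(J_{k_s})$ generates $J^G\cO_{Y'_{k_s}}$ is
$g\Omega_{k_s}$. This proves (i).

The morphism $\rho$ exists because $J\cO_\Omega$ is invertible. Over a
chart $\Spec B$ of $Y$, the blow-up of $J$ is covered by the open sets
$\Spec B[J/f]$ with $f\in J$. The preimage of such a set is the locus in
$Y'$ where $f$ generates $J^G\cO_{Y'}$. This is $\Spec B[J^G/f]$, which
proves (ii).
\end{proof}

\begin{prop}\label{prop:flat}
In {\rm(R1)}, suppose that $T\to Y$ is an equivariant morphism of
$G$-spaces, that $U$ is stable, and that $F$ is equivariant. Then the
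$U$-blow-up can be chosen stable.
\end{prop}

\begin{proof}
Let $\Bl_JY$ be given by (R1), with flat strict transform $F_1$. Then
$Y'=\Bl_{J^G}Y$ is a stable $U$-blow-up. Let $F'$ be the strict transform
of $F$ on $T\times_YY'$.

The pull-back of $F_1$ to $T\times_Y\Omega$ is a quotient of the pull-back
of $F$, and agrees with it over $U$. It is flat over $\Omega$, and $U$ is
the complement of an effective Cartier divisor in $\Omega$. So it has no
nonzero local section vanishing over $U$, and it must equal
$F'|_{T\times_Y\Omega}$. Thus $F'$ is flat over $\Omega$. Since $F'$ is
equivariant, Lemma~\ref{lem:avg}(i) shows that it is flat over $Y'$.
\end{proof}

\begin{cor}\label{cor:common}
Let $U$ be a stable open subspace of a $G$-space $Y$, and let $C$ be an
equivariant completion of $U$. There exist a stable $U$-blow-up $Y'\to Y$,
a composite $C'\to C$ of two stable $U$-admissible blow-ups, and an
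equivariant open immersion $Y'\to C'$ which is the identity on $U$. If $Y$
is proper, then $Y'=C'$.
\end{cor}

\begin{proof}
First let $f\colon T\to S$ be any equivariant morphism of $G$-spaces which
is an isomorphism over a stable open subspace $U\subset S$. Apply
Proposition~\ref{prop:flat} to $\cO_T$. We obtain a stable $U$-blow-up
$S'=\Bl_JS$ such that the strict transform $T'=\Bl_{J\cO_T}T$ is flat over
$S'$. By flatness, the part of $T'\times_{S'}T'$ over $U$ is schematically
dense. It lies in the diagonal, which is closed. Hence $T'\to S'$ is a flat
monomorphism of finite type, that is, an open immersion. If $f$ is proper,
then $T'\to S'$ is an isomorphism, since $U$ is dense in $S'$.

Now let $\Gamma$ be the schematic closure of $U$ in $Y\times C$. Both
projections of $\Gamma$ are isomorphisms over $U$, because $Y$ and $C$ are
separated. Apply the first paragraph to $\Gamma\to C$. This gives stable
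$U$-blow-ups $\Gamma_1\to\Gamma$ and $C_1\to C$ with $\Gamma_1$ open in
$C_1$. Apply it again to the proper morphism $\Gamma_1\to Y$. This gives a
stable $U$-blow-up
\[
Y'=\Bl_JY\cong\Bl_{J\cO_{\Gamma_1}}\Gamma_1 .
\]
Let $C'$ be the blow-up of $C_1$ along the schematic closure of
$V(J\cO_{\Gamma_1})$. This centre is stable and disjoint from $U$, and the
preimage of $\Gamma_1$ in $C'$ is $Y'$. If $Y$ is proper, then $Y'$ is
open, closed and dense in $C'$.
\end{proof}

\section{Completing along a closed subspace}\label{sec:env}

In this section $X$ is a $G$-space, and $Z\subset X$ is a stable closed
subspace which has an equivariant completion $\Zb$. After blowing up the
reduced boundary, we may assume that $Z$ is the complement of a stable
effective Cartier divisor $\Delta\subset\Zb$. Then $Z\to\Zb$ is affine. Let
$P=X\sqcup_Z\Zb$ be the pushout given by (R2).

An \emph{envelope} is a space $W$ together with
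\begin{itemize}
\item an effective Cartier divisor $D\subset W$ and an identification
$W\setminus D=X$;
\item a closed immersion $\Zb\to W$ extending $Z\to X$, such that
$D\cap\Zb=e\Delta$ as closed subspaces of $\Zb$, for some $e\ge1$.
\end{itemize}
No action of $G$ on $W$ is assumed.

\begin{lemma}\label{lem:env}
Envelopes exist.
\end{lemma}

\begin{proof}
By (R3) there is an affine morphism from $P$ to a space $P_0$. Write
$\cO_P$ as the filtered union of its quasi-coherent $\cO_{P_0}$-subalgebras
of finite type. Then $P=\varprojlim W_\lambda$, where the $W_\lambda$ are
spaces affine over $P_0$.

The quasi-compact open subspace $X\subset P$ is the preimage of an open
subspace $X_\lambda\subset W_\lambda$, for some $\lambda$. Let $X_\mu$ be
the preimage of $X_\lambda$ in $W_\mu$, for $\mu\ge\lambda$. The
$\cO_{X_\lambda}$-algebra $\cO_X$ is of finite type, and it is the union of
the $\cO_{X_\mu}$. So $X=X_\mu$ for large $\mu$. Similarly, the quotient
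$\cO_{\Zb}$ of $\cO_P$ is of finite type over $\cO_{P_0}$, so
$\Zb\to W_\mu$ is a closed immersion for large $\mu$. For such $\mu$, the
space $W_\mu$ contains $X$ as an open subspace and $\Zb$ as a closed
subspace, and $X\cap\Zb=Z$.

Let $\mathfrak b$ be an ideal on $W_\mu$ with zero set $W_\mu\setminus X$.
Then $\mathfrak b\cO_{\Zb}\supset\cO_{\Zb}(-e\Delta)$ for some $e\ge1$. Let
$\mathfrak a$ be the intersection of $\mathfrak b$ with the ideal of
$e\Delta$ in $W_\mu$. It has zero set $W_\mu\setminus X$, and
$\mathfrak a\cO_{\Zb}=\cO_{\Zb}(-e\Delta)$ is invertible. So the strict
transform of $\Zb$ in $\Bl_{\mathfrak a}W_\mu$ is isomorphic to $\Zb$. This
blow-up, with its exceptional divisor, is an envelope.
\end{proof}

Let $W$ be an envelope. Let $I\subset\cO_W$ be the ideal of $\Zb$, and let
$t$ denote a local equation of $D$. The direct image of $\cO_X$ on $W$ is
$\cO_W[1/t]$. The direct image of the ideal of $Z$ is the quasi-coherent
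sheaf
\[
I_\infty=I[1/t]=\bigcup_n t^{-n}I .
\]
Since $t$ is a nonzerodivisor on $\Zb$, we have $I_\infty\cap\cO_W=I$. For
a coherent $\cO_W$-module $F$ with $I\subset F\subset I_\infty$, put
\[
W[F]=\Spec_W\cO_W[F],
\]
where $\cO_W[F]\subset\cO_W[1/t]$ is the subalgebra generated by $F$. In
this algebra $t$ is a nonzerodivisor, and the quotient by the ideal
generated by $F$ is $\cO_W/I$. Hence $W[F]$ is again an envelope, and the
ideal of $\Zb$ in it is generated by $F$.

\begin{prop}\label{prop:envelope}
There is an envelope with a $G$-action extending the actions on $X$ and
$\Zb$.
\end{prop}

\begin{proof}
\emph{Step 1: we make the conormal lattice stable.}
Start with any envelope $W$. The sheaf $\cN=I_\infty/I_\infty^2$ is the
direct image under $Z\to\Zb$ of the conormal sheaf of $Z$ in $X$. So it is
an equivariant quasi-coherent sheaf on $\Zb$, independent of $W$. By (R4),
the image of $I$ in $\cN$ lies in an equivariant coherent subsheaf
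$\Lambda$. The preimage of $\Lambda$ in $I_\infty$ is the union of its
coherent subsheaves. One of these, say $F$, contains $I$ and maps onto
$\Lambda$. The ideal of $\Zb$ in $W[F]$ is $F+F^2+\cdots$, and its image in
$\cN$ is $\Lambda$. Replacing $W$ by $W[F]$, we may assume that
\begin{equation}\label{eq:lattice}
\text{the image $\Lambda$ of $I$ in $\cN$ is an equivariant subsheaf.}
\end{equation}
We will show that $G$ acts on the envelope $W_n=W[t^{-n}I]$ for all large
$n$.

\smallskip
\emph{Step 2: a morphism at a finite level.}
We have $\varprojlim W_n=\Spec_W(\cO_W+I_\infty)$, and
\[
\cO_W+I_\infty=\cO_W[1/t]\times_{\cO_{\Zb}[1/t]}\cO_{\Zb}.
\]
By (R2), applied over the charts of $W$, this limit is $P$. Again by (R2),
$G\times P$ is the pushout of $G\times X$ and $G\times\Zb$ along
$G\times Z$. The two actions therefore define a morphism
$G\times P\to P\to W$. As $W$ is of finite type over $k$, this morphism
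factors through
\[
\alpha\colon G\times W_m\longrightarrow W
\]
for some $m$. The restrictions of $\alpha$ to $G\times X$ and to
$G\times\Zb$ are the given actions. Let $\beta\colon G\times W_m\to W$ be
the projection.

\smallskip
\emph{Step 3: two estimates.}
Cover $G\times W_m$ by finitely many affine \'etale charts $\Spec R$ on
which $\beta^{-1}(D)$ and $\alpha^{-1}(D)$ are defined by single elements,
say $t$ and $t'$. Let $\fI$ and $\fI'$ be the ideals of $R$ generated by
the pull-backs of $I$ under $\beta$ and $\alpha$ respectively. The ideal of
$G\times\Zb$ in $R$ is $\fJ=t^{-m}\fI$. For $n\ge m$, since $\Spec R$ is
flat over $W_m$, its preimage in $G\times W_n$ is the spectrum of
\[
R_n=R[t^{-n}\fI]\subset R[1/t].
\]
Note that $\fI\subset t^nR_n$ and $\fJ\subset t^{n-m}R_n$. We claim that
for $n\gg0$,
\begin{equation}\label{eq:est}
t'R_n=tR_n\qquad\text{and}\qquad\fI'\subset t^nR_n .
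\end{equation}

The divisor $D\cap\Zb=e\Delta$ is stable. Hence $t'\in ut+\fJ$ for some
$u\in R$ which is a unit modulo $\fJ$. For $n\ge m+2$ we have
$\fJ\subset t^2R_n$, so $t'=vt$ with $v\in u+tR_n$. Thus $v$ is a unit
modulo $tR_n$. It is also a unit in $R_n[1/t]$, because $\alpha$ maps
$G\times X$ into $X$. So $v$ lies in no prime ideal of $R_n$. This proves
the first assertion of \eqref{eq:est}.

Since $Z$ is stable, both $\fI$ and $\fI'$ generate the ideal $\fI[1/t]$ of
$G\times Z$ in $R[1/t]$. The conormal sheaf of $G\times Z$ in $G\times X$
is the pull-back of that of $Z$ in $X$ under either of the flat maps $a$
and $\pr$. The resulting isomorphism between these two pull-backs is the
equivariant structure of the conormal sheaf. Take direct images to
$G\times\Zb$. By flat base change,
\[
\fI[1/t]\,/\,\fI^2[1/t]
\]
is the module of sections of $a^*\cN=\pr^*\cN$ over $\Spec R/\fJ$. The
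image of $\fI$ in this module corresponds to $\pr^*\Lambda$. The image of
$\fI'$ corresponds to $a^*\Lambda$, since $\alpha$ restricts to the action
on both $G\times X$ and $G\times\Zb$. By \eqref{eq:lattice} the two images
are equal. As $\fI'$ is finitely generated, there is an integer $c\ge0$,
independent of $n$, such that
\[
\fI'\subset\fI+t^{-c}\,\fI^2 .
\]
For $n\ge\max(c,m)$ this gives $\fI'\subset t^nR_n+t^{2n-c}R_n=t^nR_n$,
which proves \eqref{eq:est}.

\smallskip
\emph{Step 4: the action.}
Choose $n$ such that \eqref{eq:est} holds on all the charts. Then $t'$ is a
nonzerodivisor in $R_n$, and $(t')^{-n}\fI'\subset R_n$. By the definition
of $W_n$, the composite $G\times W_n\to G\times W_m\xrightarrow{\alpha}W$
lifts uniquely to a morphism $G\times W_n\to W_n$. This morphism extends
the action on $X$. It satisfies the axioms of an action, because $X$ is
schematically dense in the separated space $W_n$. Likewise $\Zb\to W_n$ is
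equivariant, because $Z$ is schematically dense in $\Zb$.
\end{proof}

\section{Existence of completions for smooth groups}\label{sec:glue}

\begin{prop}\label{prop:glue}
Let $X$ be a $G$-space, $Z$ a stable closed subspace, and $U=X\setminus Z$.
If $Z$ and $U$ have equivariant completions, then so does $X$.
\end{prop}

The subspace $U$ need not be dense, and it may be empty.

\begin{proof}
By Proposition~\ref{prop:envelope}, $X$ is a stable open subspace of a
$G$-space $W$ containing a stable closed subspace $\Zb$, proper over $k$,
with $\Zb\cap X=Z$. By Corollary~\ref{cor:common}, some stable $U$-blow-up
$W'=\Bl_JW$ is a stable open subspace of an equivariant completion $C$ of
$U$.

Let $J_1$ be the ideal of the schematic closure of $V(J)\setminus\Zb$ in
$W$. It is stable, and it equals $J$ on $W\setminus\Zb$. Since
$X\subset U\cup\Zb$, the set $V(J)\setminus\Zb$ lies in the closed set
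$W\setminus X$. Hence $J_1$ is the unit ideal on $X$. Put
\[
W_1=\Bl_{J_1}W,\qquad W_2=\Bl_{JJ_1}W .
\]
Then $X$ is open in $W_1$. We have proper equivariant morphisms
$W'\leftarrow W_2\to W_1$, which are isomorphisms over $W\setminus\Zb$. Let
$W^\circ$ denote the common preimage of $W\setminus\Zb$ in these three
spaces.

Let $E'\subset W'$ and $E_1\subset W_1$ be the preimages of $\Zb$. They are
proper over $k$. In particular $E'$ is closed in $C$. The stable open
subspace $C^\circ=C\setminus E'$ satisfies $C=W'\cup C^\circ$ and
$W'\cap C^\circ=W^\circ$. Gluing along open subspaces, define
\[
Y=W_1\cup_{W^\circ}C^\circ,\qquad C_2=W_2\cup_{W^\circ}C^\circ .
\]
These are quasi-separated algebraic spaces of finite type with $G$-actions,
and $X$ is a stable open subspace of $Y$. The natural morphisms $C_2\to C$
and $C_2\to Y$ are proper, as one checks over the two given open pieces of
each target. In particular $C_2$ is proper over $k$.

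The subspace $E_1$ is closed in $Y$, with complement $C^\circ$. Therefore
\[
h\colon T=C_2\sqcup E_1\longrightarrow Y
\]
is proper and surjective, and $T$ is proper over $k$. It follows that $Y$
is universally closed over $k$. The composite of $h$ with the diagonal of
$Y$ is the proper morphism $T\to T\times T\to Y\times Y$. So this diagonal
is universally closed. Being a monomorphism of finite type, it is a closed
immersion. Thus $Y$ is proper, and the schematic closure of $X$ in $Y$ is
an equivariant completion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(a)} for smooth $G$]
\emph{Suppose first that $k=k_s$ and that $G$ is connected.} By noetherian
induction we may assume that $X\neq\emptyset$, and that every stable closed
subspace other than $X$ has an equivariant completion. If $X$ is not
reduced, apply Proposition~\ref{prop:glue} with $Z=X_{\rm red}$ and
$U=\emptyset$.

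Let $X$ be reduced. The largest open subspace of $X$ which is a scheme is
dense \cite[Tag 06NH]{SP}. It is stable under $G(k)$, hence under $G$. The
irreducible components of $X$ are stable as well, since $G$ is connected.
So $X$ has a stable open subspace which is a variety. By (R5), some
nonempty stable open subspace $U\subset X$ has an equivariant completion.
Apply Proposition~\ref{prop:glue} with $Z=(X\setminus U)_{\rm red}$.

\emph{Next suppose only that $k=k_s$.} Write $G=\coprod_{i=1}^rG^0g_i$ with
$g_i\in G(k)$, and let $Y$ be a $G^0$-equivariant completion of $X$.
Consider the functor of morphisms $\phi\colon G\to Y$ such that
$\phi(hg)=h\phi(g)$ for $h$ in $G^0$. It is represented by $Y^r$, via
$\phi\mapsto(\phi(g_i))_i$. The group $G$ acts on it by
$(g\phi)(g')=\phi(g'g)$. Sending $x$ to the morphism $g\mapsto gx$ defines
an equivariant map $X\to Y^r$. This map is the closed immersion
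$x\mapsto(g_ix)_i$ into $X^r$, followed by an open immersion. The schematic
closure of its image is a $G$-equivariant completion.

\emph{Finally let $k$ be arbitrary.} An equivariant completion of $X_{k_s}$
comes from an equivariant completion $Y$ of $X_{k'}$, for some finite
Galois extension $k'/k$. The product over $k'$ of the Galois conjugates of
$Y$ has a diagonal $G_{k'}$-action and a compatible descent datum. Galois
descent is effective for algebraic spaces, so this product descends to a
proper $G$-space $Q$. The diagonal immersion of $X_{k'}$ descends to an
equivariant immersion $X\to Q$. Take its schematic closure.
\end{proof}

\section{Completions by schemes and by projective schemes}
\label{sec:scheme}

\begin{lemma}\label{lem:scheme}
Suppose that $G$ is connected, and let $J$ be an ideal on a $G$-space $Y$.
If $\Bl_JY$ is a scheme, then so is $Y'=\Bl_{J^G}Y$.
\end{lemma}

\begin{proof}
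By Lemma~\ref{lem:avg}(ii), $\Omega$ is a scheme. Let $y$ be a closed point
of $Y'$. The points $y_1,\dots,y_r$ of $Y'_{k_s}$ above $y$ form one Galois
orbit. By Lemma~\ref{lem:avg}(i), there is an affine open $A\subset\Omega$
such that some translate of $y_1$ lies in $A_{k_s}$.

For each $i$, the condition $gy_i\in A_{k_s}$ is Zariski open in
$g\in G(k_s)$. It has a solution for $i=1$, hence for every $i$ by Galois
conjugation. Since $G(k_s)$ is dense in the irreducible scheme $G_{k_s}$, a
single $g$ satisfies all these conditions. The affine open $g^{-1}A_{k_s}$
contains every $y_i$, and so does each of its finitely many Galois
conjugates. The intersection of these conjugates is affine, because $Y'$ is
separated. It descends to an affine open neighbourhood of $y$. These
neighbourhoods cover $Y'$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $Y$ be a $G$-equivariant completion of $X$, and let $\Bl_KY$ be a
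$G^0$-stable $X$-blow-up. Then some $X$-admissible blow-up of $\Bl_KY$ is a
$G$-equivariant completion of $X$.
\end{lemma}

\begin{proof}
Take the product of the ideals $g(K_{k_s})$, where $g$ runs over the
non-neutral classes of the finite group $G(k_s)/G^0(k_s)$. It is Galois
stable, so it descends to an ideal $K'$, which is the unit ideal on $X$.
The ideal $KK'$ is $G$-stable, and $\Bl_{KK'}Y$ is the blow-up of $\Bl_KY$
along the pull-back of $K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(b)} for smooth $G$]
Let $Y$ be an equivariant completion of $X$. By Nagata's theorem, $X$ also
has a completion $C$ which is a scheme, not necessarily equivariant.
Corollary~\ref{cor:common}, for the trivial group, gives an $X$-blow-up
$\Bl_JY$ which is an iterated blow-up of $C$. It is therefore a scheme.
Apply Lemma~\ref{lem:scheme} to $G^0$, and then Lemma~\ref{lem:norm} to
$K=J^{G^0}$.
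\end{proof}

For (c) we must extend line bundles which need not have any linearization.

\begin{lemma}\label{lem:pic}
Let $Y$ be an equivariant completion of $X$ which is a scheme. Every line
bundle $L$ on $X$ extends to a line bundle on some stable $X$-blow-up of
$Y$.
\end{lemma}

\begin{proof}
Extend $L$ to a coherent sheaf $F$ on $Y$. Let $G$ act on $T=G\times Y$ by
$h\cdot(g,y)=(gh^{-1},hy)$. Then $\pr\colon T\to Y$ is equivariant and
$a\colon T\to Y$ is invariant. So $a^*F$ is an equivariant sheaf on $T$. It
is invertible on $G\times X$, hence flat over $X$ via $\pr$. Let
$\pi\colon Y'\to Y$ be the stable $X$-blow-up given by
Proposition~\ref{prop:flat} for $a^*F$ and $\pr$. Let $a'$ be the action on
$Y'$.

Let $F'$ be the quotient of $\pi^*F$ by the sections vanishing on $X$. The
pull-back of $a^*F$ to $G\times Y'$ is $a'^*\pi^*F$. Since $a'$ is flat and
$a'^{-1}(X)=G\times X$, the strict transform of $a^*F$ is $a'^*F'$. Thus
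$a'^*F'$ is flat over $Y'$ via the projection $G\times Y'\to Y'$.

This projection is smooth of relative dimension $d=\dim G$. In a local
resolution of $a'^*F'$ by finite free modules, the $d$-th syzygy is flat
over $Y'$ and locally free on the fibres, so it is locally free. As $a'$ is
faithfully flat, $F'$ also has projective dimension at most $d$ at every
point. Hence $F'$ is a perfect complex. Its determinant \cite{KM} is a line
bundle on $Y'$ whose restriction to $X$ is $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(c)} for smooth $G$]
By (b) and Lemma~\ref{lem:pic}, $X$ has an equivariant completion by a
scheme $Y$ such that $X$ is the complement of an effective Cartier divisor
$D$, and $L$ extends to a line bundle $\overline L$ on $Y$.

\smallskip
\emph{Step 1: a projective blow-up, without the action.}
We construct an $X$-blow-up $\pi\colon Y_1=\Bl_JY\to Y$ and a line bundle
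$N$ on $Y$ extending a positive power of $L$, such that
\begin{equation}\label{eq:M}
M=\pi^*N\otimes J\cO_{Y_1}\ \text{ is ample,}\qquad
\pi_*(M^i)=N^i\otimes J^i\quad(i\ge1).
\end{equation}

A power of $L$ immerses $X$ in a projective space. Let $C$ be the schematic
closure of $X$ there. Apply Corollary~\ref{cor:common} to $Y$, $C$ and the
trivial group. We get an $X$-blow-up $\pi\colon Y_1\to Y$ and an ample line
bundle $M_0$ on $Y_1$ with $M_0|_X\cong L^m$, for some $m\ge1$. Since $X$
is schematically dense in $Y_1$, the pull-back $\pi^*D$ is an effective
Cartier divisor. Put $N_0=\overline L{}^m(nD)$ with $n\gg0$. The
isomorphism on $X$ extends to a map $M_0\to\pi^*N_0$ which vanishes along
$\pi^*D$. Thus
\[
M_0\cong\pi^*N_0(-E),
\]
where $E\ge\pi^*D$ is an effective Cartier divisor with support
$Y_1\setminus X$. In particular $\cO(-E)$ is $\pi$-ample.

Put $J_r=\pi_*\cO(-rE)$. The coherent sheaf $\pi_*\cO_{Y_1}/\cO_Y$ is
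supported on $D$. So for $r\gg0$ we have
$J_r\subset(\pi_*\cO_{Y_1})(-rD)\subset\cO_Y$, and $J_r$ is an ideal. Since
$\pi$ is proper and $\cO(-E)$ is $\pi$-ample, the algebra
$\bigoplus_rJ_r$ is of finite type over $\cO_Y$, and its $\Proj$ is $Y_1$.
Hence, for $r$ sufficiently large and divisible,
\[
J_{ri}=J_r^{\,i}\quad(i\ge1),\qquad J_r\cO_{Y_1}=\cO(-rE),\qquad
Y_1=\Bl_{J_r}Y .
\]
Then $J=J_r$ and $N=N_0^r$ satisfy \eqref{eq:M}.

\smallskip
\emph{Step 2: averaging.}
Put $K=J^{G^0}$, let $\pi'\colon Y'=\Bl_KY\to Y$ be the blow-up, and set
\[
M'=\pi'^*N\otimes K\cO_{Y'} .
\]
The line bundle $M'$ extends a positive power of $L$. By
Lemma~\ref{lem:norm}, it suffices to prove that $M'$ is ample.

Let $\rho\colon\Omega\to Y_1$ be as in Lemma~\ref{lem:avg}, for the group
$G^0$. By \eqref{eq:M}, a section $s$ of $M^i$, with $i\ge1$, is a section
of $N^i\otimes J^i\subset N^i\otimes K^i$. So it defines a section $s'$ of
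$M'^{\,i}$ on all of $Y'$. This section vanishes at every point outside
$\Omega$. On $\Omega$ we have $M'=\rho^*M$ and $s'=\rho^*s$. The
nonvanishing loci therefore satisfy
\[
Y'_{s'}=\rho^{-1}\bigl((Y_1)_s\bigr).
\]
As $M$ is ample and $\rho$ is affine, $\Omega$ is covered by \emph{affine}
open sets of the form $Y'_{s'}$.

\smallskip
\emph{Step 3: ampleness.}
Extend scalars to $\bar k$. By the Nakai--Moishezon criterion for proper
schemes \cite[Ch.~III, \S1]{Kl}, it suffices to show that
$(M'^{\,d}\cdot V)>0$ for every integral closed subscheme $V\subset Y'$,
where $d=\dim V$. We use induction on $d$, the case $d=0$ being clear.

For $g\in G^0(\bar k)$ and $n\in\mathbb Z$, the number $\chi(gV,M'^{\,n})$
is the Euler characteristic of $a^*M'^{\,n}$ on the fibre of
$G^0\times V\to G^0$ at $g$. It does not depend on $g$, since $G^0$ is
connected. Hence $(M'^{\,d}\cdot gV)=(M'^{\,d}\cdot V)$. By
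Lemma~\ref{lem:avg}(i), we may therefore assume that $V$ meets $\Omega$.

Then $V$ meets an affine open set $Y'_{s'}$, where $s'$ is a section of
some $M'^{\,i}$. As $V$ is proper of positive dimension, it is not
contained in this set. So $s'$ cuts out a nonzero effective Cartier divisor
$B$ on $V$. By the induction hypothesis,
\[
i\,(M'^{\,d}\cdot V)=(M'^{\,d-1}\cdot B)>0 .\qedhere
\]
\end{proof}

\section{Non-smooth groups, and the corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main} in general]
In characteristic $0$ every algebraic group is smooth, so let $k$ have
characteristic $p>0$. For a power $q$ of $p$, let
$\Fr\colon X\to X^{(q)}$ be the relative Frobenius morphism. It is finite,
and it is equivariant with respect to the Frobenius homomorphism
$G\to G^{(q)}$. For large $q$, the image $H$ of this homomorphism is smooth
\cite[Prop.~2.9.2]{Br17b}. If $X$ is a scheme, so is $X^{(q)}$. If $L$ is
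ample on $X$, then its base change $L^{(q)}$ is ample on $X^{(q)}$, and
$\Fr^*L^{(q)}\cong L^q$.

Apply the relevant part of the theorem to the action of $H$ on $X^{(q)}$.
We obtain an $H$-equivariant completion $j\colon X^{(q)}\to Y$. In case (b)
it is a scheme. In case (c) it has an ample line bundle extending a
positive power of $L^{(q)}$. After blowing up the reduced boundary, we may
assume that $X^{(q)}$ is the complement of a stable effective Cartier
divisor $D$. Regard $Y$ as a $G$-space via $G\to H$.

The sheaf $\mathcal A=j_*\Fr_*\cO_X$ is an equivariant quasi-coherent
$\cO_Y$-algebra, coherent over $X^{(q)}$. By (R4) it has an equivariant
coherent subsheaf $F$ which equals $\mathcal A$ over $X^{(q)}$. Then
$\mathcal A=\bigcup_rF(rD)$, so $F\cdot F\subset F(rD)$ for some $r$. It
follows that $F(-rD)$ is closed under multiplication. Hence
\[
\mathcal B=\cO_Y\cdot1+F(-rD)\subset\mathcal A
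\]
is an equivariant coherent subalgebra, equal to $\mathcal A$ over
$X^{(q)}$. The $G$-space $\Xb=\Spec_Y\mathcal B$ is finite over $Y$. The
preimage of $X^{(q)}$ in it is $X$, which is schematically dense because
$\mathcal B\subset\mathcal A$. So $\Xb$ is an equivariant completion. Being
finite over $Y$, it is a scheme in case (b). In case (c), the ample line
bundle on $Y$ pulls back to an ample line bundle on $\Xb$ extending a
positive power of $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) Let $\Xb$ be given by Theorem~\ref{thm:main}(b). It is integral, since
$X$ is integral and schematically dense. Normalization commutes with smooth
base change, so the action lifts to the normalization of $\Xb$. This is the
required completion. In characteristic $0$, when $X$ is smooth, apply
functorial resolution of singularities and then functorial
principalization of the ideal of the boundary. Both are equivariant and
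leave $X$ unchanged \cite[Prop.~3.9.1, Thms.~3.35, 3.36]{Ko}.

(ii) Given $f\colon X\to S$, take the schematic closure of the graph of $f$
in $\Xb\times S$.

(iii) If $G$ is smooth, take a projective equivariant completion $C$ of $U$
by Theorem~\ref{thm:main}(c), and apply Corollary~\ref{cor:common}. In
general, choose $q$ and $H$ as above. The smooth case gives an $H$-stable
$U^{(q)}$-blow-up $\Bl_JX^{(q)}$ which is quasi-projective. The ideal
$J\cO_X$ is $G$-stable, with zero set $X\setminus U$. Its blow-up is closed
in $X\times_{X^{(q)}}\Bl_JX^{(q)}$. It is therefore finite over
$\Bl_JX^{(q)}$, hence quasi-projective.
\end{proof}

\end{document}
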